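# The topological Tits alternative over arbitrary valued fields, with optimal rank and strong density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuillard and Gelander proved that a linear group over a local field contains an open solvable subgroup or a dense free subgroup. We extend this to separable linear groups over all valued fields and all reduced commutative normed rings, and to analytic groups in every characteristic. In each case we obtain the least possible rank. For finitely generated linear groups we prove the alternative for every metrizable group topology. For a large class of groups, including all finitely generated Zariski dense subgroups of $\mathrm{SL}_n(\mathbb Z)$ with a $p$-adic topology, the dense free subgroup can be chosen so that all its non-cyclic subgroups are Zariski dense.

## 1. Introduction

Subgroups carry the induced topology. A *valued field* is a field with a non-trivial real absolute value. A *normed ring* is a unital ring with a function $\|\cdot\|\ge0$, vanishing only at $0$, such that $\|a-b\|\le\|a\|+\|b\|$ and $\|ab\|\le\|a\|\|b\|$.

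### Previous results

Let $k$ be a local field and let $\Gamma\le \mathrm{GL}_n(k)$ have no open solvable subgroup. Extending [3], Breuillard and Gelander proved that $\Gamma$ has a dense free subgroup [4, Theorem 1.3].

If $\Gamma$ is generated by $r$ elements, they obtain rank $r$ in characteristic zero and rank $r+n^2$ in positive characteristic [4, Theorem 5.1]. In positive characteristic they reach rank $r$ only under extra hypotheses, such as compactness of the closure.

They also treat finite products of local fields, certain adelic topologies, and analytic groups over local fields of characteristic zero. They point out that their argument needs linearity in positive characteristic [4, §5.4]. Dense free subgroups for the profinite and normal topologies were constructed by Margulis–Soifer [14] and Gelander–Glasner [9].

Following Breuillard, Green, Guralnick and Tao [5], a non-abelian free subgroup of a semisimple algebraic group is *strongly dense* if all its non-cyclic subgroups are Zariski dense. Such subgroups exist over sufficiently transcendental fields [5, 6]. See [6] for special cases over global fields and [13] for Hitchin representations. Problem 1 of [5] asks whether every finitely generated Zariski dense subgroup contains one.

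To my knowledge these are the strongest previous results in the directions considered here.

### New results

Throughout, $\mathcal G$ is one of the following:

1. $\mathrm{GL}_n(A)$, where $A$ is a reduced commutative normed ring;
2. a finite-dimensional analytic group over a complete valued field of any characteristic.

In case 1, $A$ may be any valued field, such as $\mathbb C_p$ or $\mathbb C((t))$, or the ring of continuous functions on a compact space.

**Theorem A.** *Let $\Gamma\le\mathcal G$ have no open solvable subgroup.*

*(a) If $\Gamma$ is separable, it contains a dense free subgroup of countably infinite rank.*

*(b) If $\gamma\in\Gamma^r$ generates a dense subgroup of $\Gamma$, then every neighbourhood of $\gamma$ in $\Gamma^r$ contains a free basis of a dense subgroup of $\Gamma$.*

Thus $\Gamma$ has a dense free subgroup of rank $r$ exactly when it has a dense subgroup generated by $r$ elements. Besides removing local compactness, this improves [4] over local fields of positive characteristic: it replaces $r+n^2$ by $r$ and removes the linearity assumption.

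**Theorem B.** *Let $A$ be any commutative ring, and give $\Gamma\le\mathrm{GL}_n(A)$ any second countable Hausdorff group topology. Either every finitely generated subgroup of $\Gamma$ has a relatively open solvable subgroup, or $\Gamma$ has a dense free subgroup.*

In particular, the alternative of [4] holds for every metrizable group topology on a finitely generated linear group.

Now let $G$ be a split simple adjoint group over a local field $k$ of characteristic zero. An element of $G(k)$ is *loxodromic* if it lies in a split maximal torus and no root takes a value of absolute value $1$ on it.

**Theorem C.** *Let $\Gamma\le\mathcal G$ be generated by $\gamma\in\Gamma^r$. Let $\rho:\Gamma\to G(k)$ be a discontinuous homomorphism whose image is Zariski dense and contains a loxodromic element. Then every neighbourhood of $\gamma$ in $\Gamma^r$ contains a free basis of a dense subgroup which $\rho$ maps isomorphically onto a strongly dense subgroup of $G$.*

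For example, this applies to $\mathrm{SL}_n(\mathbb Z[1/p])$ with its real topology, taking $k=\mathbb Q_p$.

**Corollary D.** *Let $G$ be a connected absolutely almost simple group over a field $K$ of characteristic zero. Let $\Gamma\le G(K)$ be Zariski dense and generated by $r$ elements. Assume one of the following:*

*(i) some $\operatorname{tr}\operatorname{Ad}(g)$, $g\in\Gamma$, is not a totally real algebraic number;*

*(ii) $G$ is quasi-split over $\mathbb R$ for some embedding $K\to\mathbb R$.*

*Then $\Gamma$ contains a strongly dense free subgroup of rank $r$. Given any non-archimedean absolute value on $K$ for which $\Gamma$ is non-discrete, this subgroup can also be chosen dense in $\Gamma$.*

This answers Problem 1 of [5] for these groups, which include all finitely generated Zariski dense subgroups of $\mathrm{SL}_n(\mathbb R)$. It does not settle that problem in general.

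**Sharpness.** Separability is needed in Theorem A(a). The group
$$\mathrm{SL}_2(\mathbb Q[t])\times\mathbb C^\times\le\mathrm{GL}_3(\mathbb C((t)))$$
has no open solvable subgroup. A dense subgroup surjects onto the discrete group $\mathbb C^\times$, so it is uncountable. It therefore meets the central factor non-trivially and is not free.

Finite rank cannot be required in Theorem B, even for finitely generated $\Gamma$. As noted in [4, §1.1], closed hyperbolic surface groups with the profinite topology are counterexamples.

**Method.** We follow the idea of [3, 4] of perturbing generators into ping-pong position. Section 2 does this for arbitrary first countable topologies, using a minimal-rank argument in the spirit of Goldsheid–Margulis [10]. There are two main new ingredients. Section 3 recovers the original generators from the perturbed ones by a contracting iteration. Section 5 shows that Zariski density is detected by a triple of attracting flags.

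We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. A *null sequence* is one that converges to $1$. Representations need not be continuous, and group topologies need not be Hausdorff unless this is stated.

## 2. Free bases in prescribed open sets

We use the following result.

**Lemma 2.1** ([4, Lemma 2.1]). *If $I$ is an infinite subset of a finitely generated integral domain $R$, there is an embedding of $R$ in a local field under which $I$ is unbounded.*

Let $\Gamma$ be a topological group and $\rho:\Gamma\to\mathrm{GL}_n(K)$ a representation, with $K$ algebraically closed. For $\Delta\le\Gamma$, consider the Zariski closures of the sets $\rho(U)$, where $U$ is an identity neighbourhood in $\Delta$. By Noetherianity there is a least one, which we call $Z(\Delta)$.

Choosing $U'$ with $U'U'^{-1}\subset U$ shows that $Z(\Delta)$ is a group. It is normalized by $\rho(\Delta)$ and increases with $\Delta$. The subgroup $\Delta\cap\rho^{-1}(Z(\Delta))$ is open and normal in $\Delta$. For every $U$, the set $\rho(U)\cap Z(\Delta)^\circ$ is Zariski dense in $Z(\Delta)^\circ$.

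**Proposition 2.2.** *Suppose that $\Gamma$ is countable and first countable, and that $Z(\Delta)^\circ$ is non-solvable for some finitely generated $\Delta\le\Gamma$. Given non-empty open sets $O_1,O_2,\ldots\subset\Gamma$, there are $y_j\in O_j$ such that the $\rho(y_j)$ freely generate a free group.*

*Proof.* We may assume that $K$ is countable.

**Step 1: a representation.** Enlarge $\Delta$, keeping it finitely generated, so that $\dim Z(\Delta)$ is maximal. Then $H=Z(\Delta)^\circ$ does not change when finitely many elements are adjoined to $\Delta$. Hence $\rho(\Gamma)$ normalizes $H$ and acts on the non-trivial semisimple group $\bar H=H/\operatorname{Rad}H$. The outer automorphism group of $\bar H$ is finite [11, §27.4]. Enlarging $\Delta$ again, we may assume that $\Delta$ and $\Gamma$ have the same image in it.

Let $N$ be the number of positive roots of $\bar H$. Let $V_0\subset\bigwedge^N\operatorname{Lie}\bar H$ be the span of the lines $\bigwedge^N\operatorname{Lie}R_u(B)$, where $B$ runs over the Borel subgroups. This module is generated by a highest weight vector of non-zero weight. It therefore has a unique maximal proper submodule, with non-trivial irreducible quotient $V$ [11, §31.2].

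All automorphisms of $\bar H$ preserve $V_0$ and this submodule. We obtain a representation $\pi:\Gamma\to\mathrm{GL}(V)$ that factors through $\rho$. Let $S\le\mathrm{SL}(V)$ be the image of $\bar H$. It is infinite and connected, acts irreducibly, and is normalized by $\pi(\Gamma)$. Moreover,
$$\pi(\Gamma)\subset S\,\pi(\Delta),\tag{1}$$
and, for every identity neighbourhood $U\subset\Delta$,
$$\pi(U)\cap S\ \text{ is Zariski dense in }S.\tag{2}$$

**Step 2: limits of minimal rank.** By (2), some null sequence $(h_i)$ in $\Delta$ has distinct images in $S$. Apply Lemma 2.1 to the ring generated by the entries of $\pi(\Delta)$. After passing to a subsequence, we obtain an embedding of this ring in a local field $k$ with $\|\pi(h_i)\|\to\infty$. Since $K$ is countable, the embedding extends to $K\to\bar k$. Extend scalars to the valued field $\bar k$, and omit $\pi$ from the notation.

Write $P_i\rightsquigarrow P$ if $P\neq0$ and suitable scalar multiples of the $P_i$ converge to $P$. Every sequence of non-zero matrices over $k$ has a subsequence that converges in this sense.

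Let $\mathcal P$ be the set of matrices over $k$ that arise as such limits of null sequences in $\Delta$. It is invariant under conjugation by $\Delta$. Suppose that $P,Q\in\mathcal P$, that $(z_j)$ is null in $\Delta$, and that $Pz_jQ\rightsquigarrow P'$ over $k$. A diagonal argument shows that $P'\in\mathcal P$.

Let $m$ be the least rank of an element of $\mathcal P$. The $h_i$ are unbounded and have determinant $1$, so $1\le m<\dim V$.

*Claim 1. If $P,Q\in\mathcal P$ have rank $m$ and $x\in\Gamma$, then $PsxQ$ has rank $m$ for some $s\in S$.*

By (1) we may assume $x\in\Delta$. Replacing $Q$ by $xQx^{-1}$, we may assume $x=1$. By irreducibility and (2), there is a null sequence $(z_j)$ in $\Delta$, with images in $S$, such that $Pz_jQ\ne0$. If all these matrices had rank less than $m$, a rescaled limit would contradict the minimality of $m$.

*Claim 2. There is a null sequence $(g_i)$ in $\Delta$ with $g_i^{\pm1}\rightsquigarrow P_\pm$, where both $P_\pm$ have rank $m$.*

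Take a null sequence with $u_i\rightsquigarrow P$ of rank $m$ and $u_i^{-1}\rightsquigarrow Q$. By irreducibility, connectedness and (2), choose a null sequence $(z_j)$ with both $Pz_j^{\pm1}Q\ne0$. Pass to a subsequence so that $Pz_j^{\pm1}Q\rightsquigarrow P_\pm$. If $i(j)$ grows fast enough, then $g_j=u_{i(j)}z_ju_{i(j)}^{-1}$ is null and $g_j^{\pm1}\rightsquigarrow P_\pm$. These limits lie in $\mathcal P$ and have rank at most $m$, so their rank is $m$.

From now on let $\Gamma$ and $S$ act on $E=\bigwedge^mV$, which has dimension at least $2$. On $E$ we have
$$g_i^{\pm1}\rightsquigarrow v_\pm\otimes f_\pm,$$
where $v\otimes f$ denotes the map $w\mapsto f(w)v$. The product of the two limits has rank at most one and is a limit of scalars, so it vanishes. Hence $f_-(v_+)=0$.

For $f\in\{f_+,f_-\}$, $v\in\{v_+,v_-\}$ and $x\in\Gamma$, Claim 1 says that
$$s\mapsto f(sv)\ \text{ is not identically zero on the coset }Sx=xS.\tag{3}$$

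**Step 3: control of all powers.**

*Claim 3. For $f,v$ as in (3), every non-empty open $O\subset\Gamma$ contains an element $y$ with*
$$\inf_{l\in\mathbb Z\setminus\{0\}}\ |f(y^lv)|\,/\,\|y^l\|>0.$$

Fix $x\in O$. By (3), none of the six functions
$$f_+(bav_+),\quad f(av_+),\quad f_+(bv),\quad f_-(a^{-1}b^{-1}v_-),\quad f(b^{-1}v_-),\quad f_-(a^{-1}v)$$
vanishes identically on the irreducible variety of pairs $(a,b)\in xS\times S$. By (2), all six are non-zero at some $a,b\in\Gamma$ with $ab\in O$.

Put $y_i=ag_ib$, which lies in $O$ for large $i$. Then $y_i^{\pm1}\rightsquigarrow\Pi_\pm$, where
$$\Pi_+=av_+\otimes f_+b,\qquad \Pi_-=b^{-1}v_-\otimes f_-a^{-1}.$$
Both operators have non-zero trace and satisfy $f(\Pi_\pm v)\ne0$. Rescale them to be idempotent.

By continuity of roots, $y_i$ has a simple dominant eigenvalue for large $i$. Dividing $y_i$ by it gives $\Pi_i+N_i$, where $\Pi_i\to\Pi_+$ is the spectral projection, $\Pi_iN_i=N_i\Pi_i=0$, and $N_i\to0$. The powers $\Pi_i+N_i^l$ tend to $\Pi_+$ uniformly in $l\ge1$. The same applies to $y_i^{-1}$. So $y=y_i$ works for large $i$.

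**Step 4: ping-pong.** Apply Claim 3 with $(f,v)=(f_-,v_+)$ to obtain an element $c\in\Gamma$. Since $f_-(v_+)=0$, there are $\eta>0$ and a neighbourhood $X$ of $[v_+]$ in $\mathbb P(E)$ such that the set
$$Y=\{[w]:|f_-(w)|\ge\eta\|w\|\}$$
is disjoint from $X$ and contains $c^lX$ for every $l\ne0$.

Every non-empty open set $O$ contains an element $z$ with $z^lY\subset X$ for all $l\neq0$. To see this, take $y\in O$ from Claim 3 with $(f,v)=(f_+,v_-)$. As $i\to\infty$, a scalar multiple of $g_iy^lg_i^{-1}$ equals
$$f_+(y^lv_-)\,v_+\otimes f_-+o(\|y^l\|),$$
uniformly in $l\ne0$. After division by $f_+(y^lv_-)$, this tends uniformly to $v_+\otimes f_-$. Hence $z=g_iyg_i^{-1}$ works for large $i$.

Choose such an element $z_j\in c^{-j}O_jc^j$, and put $y_j=c^jz_jc^{-j}$ and $X_j=c^jX$. The sets $X_j$ are pairwise disjoint, and $y_j^lX_i\subset X_j$ whenever $i\ne j$ and $l\ne0$. A non-empty reduced word $y_{j_1}^{l_1}\cdots y_{j_t}^{l_t}$ maps $X_i$ into $X_{j_1}$ for any $i\ne j_1,j_t$. So it acts non-trivially. ∎

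**Lemma 2.3.** *Let $A$ be a commutative ring and $\Delta\le\mathrm{GL}_n(A)$ a finitely generated group. There are finitely many representations $\rho_i$ of $\mathrm{GL}_n(A)$ over fields whose common kernel in $\Delta$ is nilpotent.*

*Proof.* We have $\Delta\le\mathrm{GL}_n(R)$ for a finitely generated subring $R$. This ring has finitely many minimal primes, and their intersection is a nilpotent ideal. Each of them is the contraction of a prime of $A$. Reduce modulo those primes of $A$. ∎

In a Hausdorff group, closures of solvable subgroups are solvable. This has two consequences that we use below:

- A virtually solvable Hausdorff group has an open normal solvable subgroup.
- If a Hausdorff group has no open solvable subgroup, then neither does any dense subgroup.

**Proof of Theorem B.** Suppose that a finitely generated $\Delta\le\Gamma$ has no open solvable subgroup. Take $\rho_i$ from Lemma 2.3, with associated groups $Z_i(\Delta)$.

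If all $Z_i(\Delta)^\circ$ were solvable, then $\Delta\cap\bigcap_i\rho_i^{-1}(Z_i(\Delta))$ would be virtually solvable and open in $\Delta$, a contradiction. So Proposition 2.2 applies to a countable dense subgroup of $\Gamma$ containing $\Delta$. Let the $O_j$ run through a base of its topology. ∎

## 3. Recovering the generators by a contraction

A *gauge* on a topological group $\Gamma$ is a function $|\cdot|:\Gamma\to[0,1]$, vanishing only at $1$, such that the sets $\{|g|<\varepsilon\}$ form a base of identity neighbourhoods and the following hold for some $C\ge2$:

- (G1) $|g^{-1}|=|g|$ and $|gh|\le C\max(|g|,|h|)$.
- (G2) For each $g$ there is $C_g$ such that $|{}^gh|\le C_g|h|$ for all $h$.
- (G3) $|[g,h]|\le C|g||h|$ whenever $|g|,|h|\le1/C$.

These imply
$$|{}^gh|\le C|h|\qquad\text{whenever }|g|\le1/C.\tag{4}$$
Indeed, use ${}^gh=[g,h]h$ if $|h|\le1/C$, and $|{}^gh|\le1$ otherwise.

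Fix a gauge and a generating tuple $\gamma\in\Gamma^r$. Let $F$ be the free group on $e_1,\dots,e_r$. For $x\in\Gamma^r$ and $w\in F$, put
$$d(x)=\max_j|\gamma_j^{-1}x_j|,\qquad \partial w(x)=w(\gamma)^{-1}w(x).$$
Then
$$\partial(uw)={}^{w(\gamma)^{-1}}(\partial u)\cdot\partial w,\qquad \partial(w^{-1})={}^{w(\gamma)}(\partial w)^{-1}.\tag{5}$$

For $0<\delta\le1$, let $L_\delta(w)$ be the least non-negative constant such that $|\partial w(x)|\le L_\delta(w)\,d(x)$ whenever $d(x)\le\delta$. By (5), (G1) and (G2), we have $L_\delta(w)\le L_1(w)<\infty$. Define
$$\|w\|_\delta=\max\big(|w(\gamma)|,\ \delta L_\delta(w)\big).$$
For fixed $w$, we have $\|w\|_\delta\to|w(\gamma)|$ as $\delta\to0$. We always take $\delta$ so small that $\delta L_1(e_j^{\pm1})\le1/C$ for all $j$.

**Lemma 3.1.** *The sets $\{\|w\|_\delta<\varepsilon\}$ form a base of identity neighbourhoods for a group topology on $F$. Moreover,*
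$$\|[u,w]\|_\delta\le C^4\|u\|_\delta\|w\|_\delta\qquad\text{if }\ \|u\|_\delta,\|w\|_\delta\le C^{-2}.$$

*Proof.* We drop the subscript $\delta$. Let $d(x)=t\delta$ with $t\le1$, and put
$$g=u(\gamma),\quad h=w(\gamma),\quad \eta=\partial u(x),\quad\zeta=\partial w(x).$$
Then $|g|\le\|u\|$, $|h|\le\|w\|$, $|\eta|\le t\|u\|$ and $|\zeta|\le t\|w\|$.

Suppose that $\|u\|,\|w\|\le C^{-2}$. By (4) and (5), we have $\|uw^{-1}\|\le C^2\max(\|u\|,\|w\|)$. Direct expansion gives
$$\partial[u,w](x)=[g,h]^{-1}[g\eta,h\zeta]={}^{hgh^{-1}}[\eta,h\zeta]\cdot{}^h[g,\zeta].$$
By (G1), (G3) and (4), this has gauge at most $C^4t\|u\|\|w\|$. Together with (G3) applied to $[g,h]$, this proves the commutator estimate.

It remains to show that conjugation by $u=e_j^{\pm1}$ is continuous at $1$. For this $u$ we have $|\eta|\le t/C$, and
$$\partial({}^uw)(x)={}^g\big([h^{-1},\eta]\cdot{}^\eta\zeta\big).$$
Hence $\|{}^uw\|\le C^2C_g\|w\|$ whenever $\|w\|\le1/C$. ∎

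Write $F_\delta$ for this first countable topological group. The evaluation map $w\mapsto w(\gamma)$ is continuous on it.

**Lemma 3.2.** *There are open neighbourhoods $O_j$ of $e_j$ in $F_\delta$ such that, for any $u_j\in O_j$, the elements $u_1(\gamma),\dots,u_r(\gamma)$ generate a dense subgroup of $\Gamma$.*

*Proof.* Choose $O_j$ so that each $u_j\in O_j$ has the form $e_jw_j^{-1}$ with $\|w_j\|_\delta<\delta/2$. Put $y_j=u_j(\gamma)=\gamma_jw_j(\gamma)^{-1}$, and define $\Phi:\Gamma^r\to\Gamma^r$ by
$$\Phi(x)_j=y_j\,w_j(x).$$
Then $\gamma_j^{-1}\Phi(x)_j=\partial w_j(x)$ and $L_\delta(w_j)\le1/2$. So $d(\Phi(x))\le d(x)/2$ whenever $d(x)\le\delta$.

Since $d(y)\le\delta$, the iterates $\Phi^i(y)$ converge to $\gamma$. All their coordinates lie in $\langle y_1,\dots,y_r\rangle$. The closure of this subgroup therefore contains every $\gamma_j$. ∎

Next we recall Zassenhaus's commutator argument. Call $g\in\Gamma$ *small* if $|g|<1/(2C^4)$. For a subset $\Sigma$ of a group, put $\Sigma_1=\Sigma$ and $\Sigma_{i+1}=\{[s,c]:s\in\Sigma,\ c\in\Sigma_i\}$.

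**Lemma 3.3.** *Let $\Sigma$ be either a finite set of small elements of $\Gamma$, or a finite subset of $F_\delta$ whose values at $\gamma$ are small. In the second case take $\delta$ sufficiently small in terms of $\Sigma$. Then every identity neighbourhood contains $\Sigma_i$ for all large $i$. Consequently, the quotient of $\langle\Sigma\rangle$ by any open normal subgroup is nilpotent.*

*Proof.* In the second case, choose $\delta$ so that $\|s\|_\delta<1/(2C^4)$ for all $s\in\Sigma$. By (G3), respectively Lemma 3.1, the maximal size of an element of $\Sigma_i$ is at least halved at each step.

A group generated by $\Sigma$ in which $\Sigma_i$ is trivial is nilpotent. Indeed, $\Sigma_{i-1}$ is then central, and one concludes by induction. ∎

The first case of this lemma does not require $\Gamma$ to be finitely generated.

## 4. Proof of Theorem A

**Lemma 4.1.** *The group $\mathcal G$, and hence each of its subgroups, has a gauge.*

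*Proof.* In case 1, give $M_n(A)$ the maximum row sum norm and put
$$|g|=\min\big(1,\ \max(\|g-1\|,\|g^{-1}-1\|)\big).$$
If $\|g-1\|\le1/2$, then $\|g^{-1}-1\|\le2\|g-1\|$, so this function defines the right topology. Properties (G1) and (G2) follow from submultiplicativity. Property (G3) follows from
$$[g,h]-1=\big((g-1)(h-1)-(h-1)(g-1)\big)g^{-1}h^{-1}.$$

In case 2, take a chart $\varphi$ centred at $1$. Put $|g|=\max(\|\varphi(g)\|,\|\varphi(g^{-1})\|)$ on a small symmetric identity neighbourhood, and $|g|=1$ elsewhere. Since constants may be enlarged, the inequalities only need checking near $1$. There (G1) and (G2) hold because analytic maps are locally Lipschitz. Property (G3) holds because the commutator map is analytic and is trivial when either variable is $1$. ∎

The next lemma replaces the adjoint representation in positive characteristic. The Noetherian argument is taken from work on linearity of analytic groups [8, 12].

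**Lemma 4.2.** *In case 2 there are an open subgroup $U\le\mathcal G$ and a finite-dimensional representation $\rho_0$ of $\mathcal G$ such that $U\cap\ker\rho_0$ is abelian.*

*Proof.* Over $\mathbb R$ or $\mathbb C$, take the identity component and the adjoint representation.

Over a non-archimedean field, rescale a chart centred at $1$ so that conjugation is given on the closed unit polydisc by a convergent series
$${}^xy=y+\sum_\alpha a_\alpha(x)y^\alpha.$$
The coordinates of the $a_\alpha$ lie in a Tate algebra, which is Noetherian [2, §5.2.6]. So, for some $m$, those with $|\alpha|\le m$ generate the same ideal as all of them.

Let $\rho_0$ be the conjugation action of $\mathcal G$ on $m$-jets of analytic functions at $1$. Let $U$ be an open subgroup inside the polydisc; such subgroups exist by [17, Part II, Chapter IV]. If $x\in U\cap\ker\rho_0$, then $a_\alpha(x)=0$ for $|\alpha|\le m$, and hence for all $\alpha$. Thus $x$ is central in $U$. ∎

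**Lemma 4.3.** *If $\Gamma\le\mathcal G$ has no open solvable subgroup, there are a finite set $\Sigma\subset\Gamma$ of small elements and a representation $\rho$ of $\Gamma$ over a field such that $\rho(\langle\Sigma\rangle)$ is not virtually solvable.*

*Proof.* Put $U=\mathcal G$ in case 1, and take $U$ from Lemma 4.2 in case 2. By Zassenhaus's theorem [18, Chapter 3], the derived length of a solvable linear group over a field is bounded in terms of its degree. So solvable subgroups of $U$ have bounded derived length. In case 1 this uses the embedding of the reduced ring $A$ in a product of fields. In case 2 it uses Lemma 4.2.

The small elements of $\Gamma\cap U$ generate an open subgroup of $\Gamma$, which is not solvable. By the bound on derived length, some finite set $\Sigma$ of them generates a non-solvable group.

This group is not virtually solvable either. Otherwise it would have an open normal solvable subgroup, with nilpotent quotient by Lemma 3.3, and so it would be solvable.

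Now take for $\rho$ a suitable $\rho_i$ from Lemma 2.3 in case 1, and $\rho_0$ in case 2. ∎

**Proof of Theorem A.** (a) Passing to a dense subgroup, we may assume that $\Gamma$ is countable. Take $\Sigma$ and $\rho$ from Lemma 4.3, and put $\Delta=\langle\Sigma\rangle$. By Lemma 3.3, the group $\rho(\Delta)/(\rho(\Delta)\cap Z(\Delta))$ is nilpotent.

Finite-by-nilpotent groups are virtually nilpotent. So if $Z(\Delta)^\circ$ were solvable, then $\rho(\Delta)$ would be virtually solvable, contrary to our choice. Hence Proposition 2.2 applies. Let the $O_j$ run through a countable base.

(b) We may assume that $\gamma$ generates $\Gamma$. Take $\Sigma$ and $\rho$ from Lemma 4.3, lift $\Sigma$ to a finite set $\tilde\Sigma\subset F$, and choose $\delta$ as in Lemma 3.3.

Apply the argument of (a) to the group $F_\delta$, the subgroup $\langle\tilde\Sigma\rangle$, and the representation $w\mapsto\rho(w(\gamma))$. It shows that the hypothesis of Proposition 2.2 holds.

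Take $O_1,\dots,O_r$ from Lemma 3.2. Shrink them so that evaluation maps their product into the prescribed neighbourhood of $\gamma$. Proposition 2.2 gives $u_j\in O_j$ such that the $\rho(u_j(\gamma))$, and hence the $u_j(\gamma)$, freely generate a free group. By Lemma 3.2, the $u_j(\gamma)$ generate a dense subgroup. ∎

## 5. Strong density

Let $G$ be a split simple adjoint group over a local field $k$ of characteristic zero, with flag variety $\mathcal B$. Algebraic statements are understood over $\bar k$. We give $\mathcal B(k)$ the metric from a projective embedding.

We recall some standard facts. An element $g\in G(k)$ is loxodromic exactly when it fixes a flag $g^+\in\mathcal B(k)$ at which all eigenvalues of its derivative have absolute value less than $1$. This flag is unique. Put $g^-=(g^{-1})^+$. Then $g^i\xi\to g^+$ for every flag $\xi$ opposite to $g^-$.

### Three flags detect Zariski density

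**Proposition 5.1.** *There is a proper $G$-invariant Zariski closed subset $D\subset\mathcal B^3$ with the following property. Let $h_1,h_2,h_3\in G(k)$ be loxodromic, with the six flags $h_j^\pm$ pairwise opposite. If $(h_1^+,h_2^+,h_3^+)\notin D$, then $\langle h_1,h_2,h_3\rangle$ is Zariski dense.*

*Proof.* Suppose that the group is not Zariski dense. Replacing the $h_j$ by positive powers, we may assume that they lie in a maximal proper connected algebraic subgroup $H$.

By the Borel–Tits theorem [11, §30], $H$ is parabolic or reductive. A connected subgroup with a non-trivial central torus lies in a proper parabolic subgroup, so $H$ is parabolic or semisimple. In characteristic zero there are finitely many conjugacy classes of connected semisimple subgroups [16]. Hence there are finitely many possibilities for $H$ up to conjugacy.

For $i\ne j$, iterating $h_i^{\pm1}$ shows that both $h_i^\pm$ lie in the closure of the $H$-orbit of each of $h_j^\pm$. Orbits with the same closure coincide, so all six flags lie in a single $H$-orbit $\Omega$.

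Put $h=h_1$. Let $T_H$ be a maximal torus of $H$ containing $h$. It is contained in the maximal torus $T=Z_G(h)^\circ$ of $G$. Since $h$ is regular, $T_H$ fixes only finitely many flags, and $h^+$ is one of them. All maximal tori of $H$ are conjugate, so only finitely many pairs $(H,\Omega)$ arise, up to conjugacy.

Let $D$ be the union of the closures of the corresponding sets $G\cdot\Omega^3$. It remains to prove that
$$\dim (G\cdot\Omega^3)<3\dim\mathcal B.$$

For an $\operatorname{Ad}h$-invariant subspace $\mathfrak v$ of $\mathfrak g=\operatorname{Lie}G$, write $\mathfrak v=\mathfrak v_-\oplus\mathfrak v_0\oplus\mathfrak v_+$, according as the eigenvalues have absolute value less than, equal to, or greater than $1$. Thus $\mathfrak g_0=\operatorname{Lie}T$.

Let $\mathfrak h=\operatorname{Lie}H$. Computing the dimension of $\Omega$ at $h^+$ and at $h^-$ gives $\dim\Omega=\dim\mathfrak h_-=\dim\mathfrak h_+$. Put
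$$q=\dim\mathcal B-\dim\Omega,\qquad e=\dim\mathfrak g_0-\dim\mathfrak h_0 .$$
Then $\dim G/H=2q+e$, and
$$\dim (G\cdot\Omega^3)\le\dim G/H+3\dim\Omega=3\dim\mathcal B+e-q.$$
We must show that $e<q$. If $e=0$, this holds because $H\ne G$.

Suppose that $e>0$. Then $H$ does not have maximal rank, so $H$ is semisimple and $G$ has rank at least $2$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ as $H$-modules, so that $\dim\mathfrak m_0=e$ and $\dim\mathfrak m_+=q$. Since $H$ is maximal and $G$ is simple, $N_G(H)^\circ=H$. Hence $\mathfrak m$ has no non-zero $H$-invariant vector.

Call a weight $\beta$ of $T_H$ positive if $|\beta(h)|>1$. This defines a system of simple roots of $H$, with root vectors $X_\beta$. The map
$$\mathfrak m_0\longrightarrow\bigoplus_{\beta\text{ simple}}\mathfrak m_\beta\subset\mathfrak m_+,\qquad v\longmapsto\sum_\beta[X_\beta,v],$$
is injective. Indeed, a non-zero vector in its kernel would be a highest weight vector of weight zero, and so would be invariant. Thus $e\le q$.

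If $e=q$, then every positive weight of $\mathfrak m$ is a simple root of $H$. In particular, every root of $G$ restricts to a root of $H$.

Take a weight $\beta$ of $\mathfrak m$ that maximizes $|\beta(h)|$. It is positive, hence a simple root. It is a highest weight, hence dominant. Distinct simple roots have non-positive inner product, so $\beta$ is orthogonal to all the other simple roots. Therefore $\{\pm\beta\}$ is a component of the root system of $H$, and the sum of $\beta$ and a root of $H$ is never a root of $H$.

On the other hand, $\beta$ is the restriction of a root $\alpha$ of $G$. The root system of $G$ is irreducible of rank at least $2$, so there is a root $\alpha'$ such that $\alpha+\alpha'$ is a root. Restricting to $T_H$ gives a contradiction. Hence $e<q$. ∎

Say that a sequence in $G(k)$ *contracts from $\eta$ to $\xi$* if, on every compact set of flags opposite to $\eta$, it converges uniformly to the constant $\xi$, with Lipschitz constants tending to $0$.

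Call a family of flags *generic* if its members are pairwise opposite and no triple with distinct indices lies in $D$. This is a non-empty Zariski open condition.

**Lemma 5.2.** *Let $r\ge2$, and let $(\xi_s)$, $s\in\{\pm1,\dots,\pm r\}$, be a generic family in $\mathcal B(k)$. Suppose that $y_{-s,i}=y_{s,i}^{-1}$ and that $(y_{s,i})_i$ contracts from $\xi_{-s}$ to $\xi_s$ for each $s$. Then, for large $i$, the elements $y_{1,i},\dots,y_{r,i}$ freely generate a discrete strongly dense subgroup.*

*Proof.* Choose compact neighbourhoods $X_s$ of the $\xi_s$ such that every selection of one point from each is generic. In particular they are disjoint. For large $i$, the element $y_s=y_{s,i}$ maps $\bigcup_{t\ne-s}X_t$ into the interior of $X_s$ and is $\frac12$-Lipschitz on that union.

A reduced word $w=y_{s_1}\cdots y_{s_l}$ maps $X_t$ into $X_{s_1}$ for every $t\ne-s_l$. Taking also $t\ne s_1$ proves freeness and discreteness.

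If $w$ is cyclically reduced, it contracts $X_{s_1}$ into its interior. It is therefore loxodromic, with $w^+\in X_{s_1}$. The same conclusion holds for every $w\neq1$: write $w=uw_0u^{-1}$ without cancellation, with $w_0$ cyclically reduced, and use $w^+=uw_0^+$.

Consider two or three elements with distinct attracting ends in the Cayley tree. After a simultaneous conjugation, these ends begin with different letters. For two ends, move a vertex of the geodesic joining them to the identity. For three ends, move the centre of their tripod to the identity. Hence the attracting flags of these elements are pairwise opposite and, in the case of three elements, form a triple outside $D$.

A non-cyclic subgroup contains three pairwise non-commuting elements, and their six fixed ends are distinct. By Proposition 5.1, the subgroup is Zariski dense. ∎

### Strongly dense bases in prescribed open sets

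**Proposition 5.3.** *Let $\Gamma$ be a first countable topological group. Let $\rho:\Gamma\to G(k)$ be a discontinuous homomorphism whose image is Zariski dense and contains a loxodromic element. Given non-empty open sets $O_1,\dots,O_r$, with $r\ge2$, there are $y_j\in O_j$ whose images freely generate a discrete strongly dense subgroup.*

*Proof.* The group $Z(\Gamma)$ is normal in $G$. It is non-trivial because $\rho$ is discontinuous, so it equals $G$. Thus every non-empty open subset of $\Gamma$ has Zariski dense image.

Let $V$ be the irreducible module whose highest weight $\lambda$ is the sum of the positive roots. Let $\mathcal P\subset\operatorname{End}_kV$ consist of all limits of scalar multiples of images of null sequences, now including $0$. This set is a closed monoid, invariant under conjugation by $\rho(\Gamma)$. It contains a non-scalar matrix, because $\rho$ is discontinuous and $G\to\mathrm{PGL}(V)$ is a closed embedding.

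*The set $\mathcal P$ spans $\operatorname{End}V$.* Over $\bar k$, its span is a unital algebra $\mathcal A$ normalized by $G$. If $J$ is its radical, then $JV$ is a proper $G$-submodule, so $J=0$. The connected group $G$ fixes the central idempotents of $\mathcal A$, so $\mathcal A$ is simple by Schur's lemma. Hence $\operatorname{End}V=\mathcal A\otimes\mathcal A'$, where $\mathcal A'$ is the commutant.

Suppose that $\mathcal A'$ contains a non-scalar matrix. By Schur's lemma, $\mathfrak g$ then acts non-trivially on both matrix algebras. It acts by derivations, which are inner, so each algebra contains a copy of the adjoint module in its traceless part. The Killing form now gives a non-scalar invariant in $\mathcal A\otimes\mathcal A'$, contradicting Schur's lemma. So $\mathcal A=\operatorname{End}V$.

*There is a contracting null sequence.* Let $x\in\rho(\Gamma)$ be loxodromic. On $V$ we have rank-one limits $x^{\pm i}\rightsquigarrow v_\pm\otimes f_\pm$. Since $\mathcal P$ spans, there is $Q\in\mathcal P$ with $f_+(Qv_-)\ne0$. Then $x^iQx^{-i}\rightsquigarrow v_+\otimes f_-$, so this operator lies in $\mathcal P$. Thus some null sequence $(g_i)$ has a rescaled limit of rank one.

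Use the Cartan decomposition (see [7] in the non-archimedean case) to write $\rho(g_i)=\kappa_it_i\kappa_i'$. Here $\kappa_i,\kappa_i'$ lie in a compact subgroup, and $t_i$ lies in a fixed split maximal torus, with $|\alpha(t_i)|\ge1$ for every simple root $\alpha$. Pass to a subsequence along which $\kappa_i$ and $\kappa_i'$ converge.

For every simple $\alpha$, the character $\lambda-\alpha$ is a weight of $V$. The rank-one limit therefore forces $|\alpha(t_i)|\to\infty$. In root coordinates, $t_i$ and $t_i^{-1}$ act on their respective big cells by linear maps tending to zero. So there are flags $\xi,\eta$ such that $\rho(g_i)$ contracts from $\eta$ to $\xi$, and $\rho(g_i)^{-1}$ contracts from $\xi$ to $\eta$.

*Conclusion.* Since open sets have Zariski dense image, we can choose $a_j,b_j\in\Gamma$ with $a_jb_j\in O_j$ such that the family
$$\xi_j=\rho(a_j)\xi,\qquad \xi_{-j}=\rho(b_j)^{-1}\eta\qquad(1\le j\le r)$$
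is generic. For large $i$ we have $a_jg_ib_j\in O_j$, and Lemma 5.2 applies to the images of these elements. ∎

**Proof of Theorem C.** Zariski density forces $r\ge2$. By Proposition 5.3, there are small elements $a,b\in\Gamma$ whose images freely generate a discrete subgroup of $G(k)$. Lift them to $\tilde a,\tilde b\in F$, and choose $\delta$ as in Lemma 3.3.

The words $c_1=\tilde b$, $c_{i+1}=[\tilde a,c_i]$ tend to $1$ in $F_\delta$. Their images under $w\mapsto\rho(w(\gamma))$ are non-trivial elements of a discrete free group. So this homomorphism is discontinuous on $F_\delta$.

Apply Proposition 5.3 to $F_\delta$ and the sets $O_j$ of Lemma 3.2, shrunk as in the proof of Theorem A(b). We obtain $u_j\in O_j$ such that the $\rho(u_j(\gamma))$ freely generate a strongly dense subgroup. By Lemma 3.2, the $u_j(\gamma)$ generate a dense subgroup of $\Gamma$. ∎

**Proof of Corollary D.** The group $G$ and the elements of $\Gamma$ are defined over a finitely generated subfield of $K$. In case (i), embed this subfield in $\mathbb C$ so that some adjoint trace is non-real. In case (ii), use the given real embedding. We obtain a homomorphism $\rho:\Gamma\to G^{\rm ad}(\mathbb C)$ with finite kernel and Zariski dense image.

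Let $\mathfrak l\ne0$ be the Lie algebra of the real Zariski closure of the image. The spaces $\mathfrak l+i\mathfrak l$ and $\mathfrak l\cap i\mathfrak l$ are $\Gamma$-invariant, hence ideals of $\mathfrak g_{\mathbb C}$. So $\mathfrak l$ is either $\mathfrak g_{\mathbb C}$ or a real form. In case (i), the non-real trace excludes a real form. In case (ii), $\mathfrak l$ is the given quasi-split form.

By a theorem of Benoist–Labourie and Prasad [1, 15], a Zariski dense subgroup of a real semisimple algebraic group contains an element whose hyperbolic part lies in an open Weyl chamber. In the complex and quasi-split cases, no root of $G$ vanishes identically on a Cartan subspace. Such an element is therefore loxodromic in $G^{\rm ad}(\mathbb C)$.

The first assertion now follows from Proposition 5.3, applied with the indiscrete topology on $\Gamma$.

For the second, $\Gamma$ has a base of identity neighbourhoods consisting of infinite subgroups. Since $\ker\rho$ is finite and $G^{\rm ad}(\mathbb C)$ has no small subgroups, $\rho$ is discontinuous. Theorem C applies. ∎
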